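\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\dv}{\operatorname{div}}

\title{The P\'olya--Szeg\H{o} buckling conjecture of arbitrary order:\\ ball minimality in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begingroup
\renewcommand{\thefootnote}{}
\footnotetext[0]{\textit{2020 Mathematics Subject Classification.}
Primary 35P15; Secondary 35J40, 49Q10.\par
\textit{Keywords.} Buckling load, polyharmonic operator, isoperimetric inequality, second variation.}
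\endgroup

\begin{abstract}
We prove that among open sets of given volume in $\R^n$, the ball minimizes the first clamped eigenvalue of $(-\Delta)^m u=\Lambda\sum_{k<m}c_k(-\Delta)^k u$, for all nonnegative coefficients $c_k$, provided $n\ge 8m$. Thus the ball is the first shape to buckle under any combination of compressive terms. The equality cases are determined. One consequence is a sharp Poincar\'e inequality between derivatives of consecutive orders, whose constant is given by a Bessel zero. The proof combines an averaged second variation with induction on the order. It needs no information about the sign of the eigenfunction or the regularity of the optimal set. When diameter is prescribed instead of volume, we prove ball minimality in every order and dimension. The volume problem for $n<8m$ is left as a conjecture.
\end{abstract}

\section{Introduction and main results}

Does the ball remain the weakest clamped shape when the order of the equation increases? For the bilaplacian, Rayleigh conjectured that the disk has the lowest tone, and P\'olya and Szeg\H{o}~\cite{PS} that it has the lowest buckling load. Bucur and Laugesen~\cite{BL} recently simplified the planar proof of Rayleigh's conjecture and extended it to nonlinear quotients, and proofs of both conjectures in all dimensions have since appeared \cite{Sur,DSZ45,DSZ6,DSZ47,DSZ48}. Those arguments reduce a fourth order problem to a second order one, by means that are particular to the bilaplacian.

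We treat operators of every order $2m$, with arbitrary compressive terms of lower order, in dimensions $n\ge8m$.

\subsection*{Definitions}

Let $\Omega\subset\R^n$ be a nonempty open set of finite volume, and let $\Omega^*$ be a ball of the same volume. Functions are real valued, and those in $H_0^m(\Omega)$ are extended by zero. Put
\[
 E_k(u)=\int_{\R^n}|\nabla^k u|^2\,dx=\int_{\R^n}|\xi|^{2k}|\widehat u(\xi)|^2\,d\xi .
\]
Fix nonnegative coefficients $c=(c_0,\dots,c_{m-1})$, not all zero, and define
\[
 D_c(u)=\sum_{k=0}^{m-1}c_kE_k(u),\qquad
 \Lambda_c(\Omega)=\inf_{0\ne u\in H_0^m(\Omega)}\frac{E_m(u)}{D_c(u)} .
\]
This number is the first eigenvalue of
\[
 (-\Delta)^m u=\Lambda\sum_{k=0}^{m-1}c_k(-\Delta)^k u\quad\text{in }\Omega,
 \qquad u=\nabla u=\dots=\nabla^{m-1}u=0\quad\text{on }\partial\Omega .
\]
When $D_c=E_k$ we write $\Lambda_{m,k}$. So $\Lambda_{2,0}$ is the fundamental tone of the clamped plate and $\Lambda_{2,1}$ is its buckling load.

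\subsection*{Ball minimality for every order}

\begin{theorem}[Ball minimality under arbitrary compression]\label{thm:main}
Suppose $m\ge2$ and $n\ge8m$. If $\Omega\subset\R^n$ is a nonempty open set of finite volume, then
\begin{equation}\label{eq:main}
 \Lambda_c(\Omega)\ge\Lambda_c(\Omega^*)
\end{equation}
for every choice of $c$. Equality holds if and only if $\Omega$ is contained in a ball $B'$ with $H_0^m(\Omega)=H_0^m(B')$, that is, $\Omega$ is a ball less a set of zero $H^m$-capacity.
\end{theorem}

Sections~\ref{sec:reduction}--\ref{sec:attain} prove the inequality, and Section~\ref{sec:equality} treats equality. Write $\omega$ for the volume of the unit ball $B$, and $j_p$ for the first positive zero of the Bessel function $J_p$.

\begin{corollary}[Buckling and compressed vibration]\label{cor}
Let $m$, $n$ and $\Omega$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(a)] The ball minimizes each buckling eigenvalue $\Lambda_{m,k}$, $1\le k<m$. For $k=m-1$ this gives the sharp inequality
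\[
 \int_\Omega|\nabla^m u|^2\,dx\ge j_{n/2+m-2}^2\Big(\frac{\omega}{|\Omega|}\Big)^{2/n}\int_\Omega|\nabla^{m-1}u|^2\,dx,
 \qquad u\in H_0^m(\Omega).
\]
\item[(b)] Let $\tau_1,\dots,\tau_{m-1}\ge0$, and let $\mu(\Omega)$ be the lowest clamped eigenvalue of the operator $(-\Delta)^m-\sum_k\tau_k(-\Delta)^k$. If the ball has not buckled, meaning $\mu(\Omega^*)\ge0$, then $\mu(\Omega)\ge\mu(\Omega^*)$.
\end{enumerate}
\end{corollary}

\subsection*{Lower dimensions: proved for diameter, conjectured for volume}

Theorem~\ref{thm:main} falls short of the full problem, since it says nothing when $n<8m$. Under a diameter constraint we can remove the restrictions on both the dimension and the signs of the coefficients.

\begin{proposition}[Ball minimality for given diameter]\label{prop:diam}
Let $n\ge2$, $m\ge1$ and $a_0,\dots,a_m\in\R$. If the form $\sum_k a_kE_k$ is nonnegative on $H_0^m(B_R)$, then it is nonnegative on $H_0^m(\Omega)$ for every open set $\Omega\subset\R^n$ of diameter at most $2R$. In particular, $\Lambda_c(\Omega)\ge\Lambda_c(B_R)$.
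\end{proposition}

The short proof is in Section~\ref{sec:diam}.

\begin{conjecture}[Ball minimality in all dimensions]
Inequality \eqref{eq:main} holds for all $m\ge2$ and $n\ge2$.
\end{conjecture}

The constant $8$ has not been optimized. Some dimensional restriction is built into the method, though, because the leading term in Lemma~\ref{lem:identity} has the required sign only when $n>2m+2$.

\subsection*{Prior work and sources of the method}

Szeg\H{o}~\cite{Sz} proved both planar conjectures for eigenfunctions of one sign. Building on Talenti's rearrangement method~\cite{Ta}, Nadirashvili~\cite{Na} proved Rayleigh's conjecture in the plane, and Ashbaugh and Benguria~\cite{AB} in dimensions two and three. The higher dimensional cases are due to Suragan~\cite{Sur} and to Dai, Sun and Zhang~\cite{DSZ45,DSZ6}. For buckling, a planar proof was announced by Tang and Zhang, and Dai, Sun and Zhang developed their calibration method to cover all dimensions~\cite{DSZ47,DSZ48}. Mortazavi~\cite{Mo} treats the compliance of compressed plates by a related calibration, and gives further references.

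Much less is known for $m\ge3$. Buoso and Lamberti~\cite{BuL} showed that balls are critical for the eigenvalues $\Lambda_{m,k}$ under a volume constraint, and asked whether they are local extremizers. Existence and regularity for higher order optimal shapes have been studied by Leylekian~\cite{Le}, Frank~\cite{Fr}, and De Philippis, Hirsch and Nahon~\cite{DHN}. We know of no earlier determination of the optimal shape for a buckling problem with $m\ge3$.

Our proof has two steps. The first shows that a minimizer is radial, by summing its second variations along $n$ vector fields that are conformal on each sphere about its barycenter. Summation over conformal fields is the device of Lawson and Simons~\cite{LS} and Xin~\cite{Xi}, and the centering follows Hersch~\cite{He} and Frank and Lieb~\cite{FL}. Second domain variations have been applied to smooth optimal plates by Willms and Weinberger and by Stollenwerk and Wagner~\cite{SW}. Here the sum turns out to be a buckling form of order $m-1$, evaluated at the angular derivatives of the minimizer, and this permits induction. Derivatives were used as trial functions of lower order by Payne~\cite{Pa}, and the estimate that closes our induction adapts the commutator method of Payne, P\'olya and Weinberger~\cite{PPW}; see also Hook~\cite{Ho}.

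The second step rules out spherical shells. The one-dimensional rearrangement that would handle the vibration problem is not available once the denominator contains derivatives. Instead we show that a central hole always stiffens the body by more than the displaced volume softens it.

\section{Reduction to functions with small support}\label{sec:reduction}

A dilation replaces $c$ by another admissible vector of coefficients, and so we may assume $|\Omega|=\omega$. Let $A(u)=\{u\ne0\}$ and
\begin{equation}\label{eq:relaxed}
 \Lambda=\inf\Big\{\frac{E_m(u)}{D_c(u)}:0\ne u\in H^m(\R^n),\ |A(u)|\le\omega\Big\}.
\end{equation}
Let $\lambda_c$ be the minimum of the same quotient over \emph{radial} functions in $H_0^m(B)$. Then $\Lambda\le\Lambda_c(\Omega)$ and $\Lambda\le\Lambda_c(B)\le\lambda_c$. Hence \eqref{eq:main} follows from the next result.

\begin{proposition}[Identification of minimizers]\label{prop:relaxed}
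If $m\ge2$ and $n\ge8m$, then $\Lambda=\lambda_c$. Up to translations and constant multiples, \eqref{eq:relaxed} has exactly one minimizer. It is radial, smooth and positive in $B$, and zero outside $B$.
\end{proposition}

We argue by induction on $m$. The induction hypothesis is that $\Lambda=\lambda_c$ in order $m-1$, for all coefficients. In order one this is the Faber--Krahn inequality.

Throughout, for $0\le k<m$ we abbreviate
\[
 \ell=m-k,\qquad b_k=2\ell/n .
\]
If $|A(v)|=s\omega$ with $0<s<\infty$, then dilating $v$ gives
\begin{equation}\label{eq:scale}
 E_m(v)\ge\Lambda\sum_kc_ks^{-b_k}E_k(v).
\end{equation}
The next lemma is proved in Section~\ref{sec:attain}.

\begin{lemma}[Attainment]\label{lem:attain}
The infimum \eqref{eq:relaxed} is positive and attained. Every minimizer $u$ has compact support and satisfies $|A(u)|=\omega$.
\end{lemma}

\section{Radial functions on the ball}\label{sec:radial}

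Write radial functions as $u(x)=U(t)$ with $t=|x|^2$. On such functions
\[
 \Delta^k=4^kt^{1-n/2}\,\partial_t^k\,t^{n/2+k-1}\,\partial_t^k,
\]
as one checks on powers of $t$. Integration by parts and density give
\begin{equation}\label{eq:radial}
 E_k(u)=\frac{n\omega}{2}\,4^k\int_0^\infty|U^{(k)}(t)|^2\,t^{n/2+k-1}\,dt
\end{equation}
for compactly supported radial $u\in H^k(\R^n)$.

\subsection*{A positive operator}

Put $\nu=n/2+m$ and $H=L^2((0,1),t^{\nu-1}dt)$, with norm $\norm{\cdot}$. By \eqref{eq:radial}, the map $u\mapsto\beta=(-1)^mU^{(m)}$ identifies the radial functions in $H_0^m(B)$ with $H$, and
\[
 (-1)^kU^{(k)}(t)=K_k\beta(t):=\int_t^1\frac{(\tau-t)^{\ell-1}}{(\ell-1)!}\,\beta(\tau)\,d\tau .
\]
Define compact selfadjoint operators on $H$ by
\[
 \langle T_k\beta,\beta\rangle=\lambda_cc_k4^{-\ell}\int_0^1(K_k\beta)^2\,t^{n/2+k-1}\,dt,
 \qquad T=\sum_kT_k .
\]
Then $\langle T\beta,\beta\rangle/\norm{\beta}^2=\lambda_cD_c(u)/E_m(u)$, so that the largest eigenvalue of $T$ is $1$. Explicitly,
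\begin{equation}\label{eq:T}
 T_k\beta(\tau)=\frac{\lambda_cc_k4^{-\ell}}{(\ell-1)!}\int_0^1(1-\sigma)^{\ell-1}\sigma^{n/2+k-1}(K_k\beta)(\tau\sigma)\,d\sigma .
\end{equation}

The kernels are nonnegative, and so we can choose $\beta_0\ge0$ with $T\beta_0=\beta_0$ and $\norm{\beta_0}=1$. Each $K_k\beta_0$ is nonincreasing. By \eqref{eq:T}, therefore, \emph{$\beta_0$ is positive and nonincreasing}. The corresponding function $u_0(x)=K_0\beta_0(|x|^2)$ is positive in $B$. It solves the eigenvalue equation, as one sees by averaging test functions over rotations, and hence is smooth on $\overline B$.

Let $w_k=T_k\beta_0/\beta_0$, so that $w_k\ge0$ and $\sum_kw_k=1$. Let $P_{k,\tau}$ be the probability measure on $(0,1)$ with density proportional to
\[
 (1-\sigma)^{\ell-1}\sigma^{n/2+k-1}(K_k\beta_0)(\tau\sigma).
\]
Cauchy--Schwarz gives $(K_k\beta)^2\le K_k\beta_0\cdot K_k(\beta^2/\beta_0)$. Multiplying by a weight $\vartheta\ge0$ and integrating, we get the Schur estimate
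\begin{equation}\label{eq:schur}
 \lambda_cc_k4^{-\ell}\int_0^1(K_k\beta)^2\,\vartheta(t)\,t^{n/2+k-1}dt
 \le\int_0^1\beta(\tau)^2w_k(\tau)\Big(\int\vartheta(\tau\sigma)\,dP_{k,\tau}(\sigma)\Big)\tau^{\nu-1}d\tau .
\end{equation}
To estimate the inner integral we use Chebyshev's inequality: multiplying a probability density by a nonincreasing function and renormalizing cannot raise the mean of a nondecreasing function.

\begin{lemma}[Spectral gap]\label{lem:gap}
The second eigenvalue of $T$ is at most $1-2/(\nu+1)$. In particular, the eigenvalue $1$ is simple.
\end{lemma}

\begin{proof}
By the minimax principle, it is enough to bound $\lambda_cD_c(u)/E_m(u)$ for radial $u\in H_0^m(B)$ with mean zero. Such a function equals $\Delta z$ for a radial $z=Z(t)\in H^{m+2}(\R^n)$ supported in $\overline B$, and $E_k(u)=E_{k+2}(z)$ for $k\le m$. Apply \eqref{eq:schur} with $\beta=Z^{(m+2)}$ and $\vartheta(t)=t^2$, noting that $K_k\beta=\pm Z^{(k+2)}$. The density of $P_{k,\tau}$ is $\sigma^{\nu-2}$ times a nonincreasing function, and so
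\[
 \int\sigma^2\,dP_{k,\tau}\le\frac{\nu-1}{\nu+1}.
\]
Summing over $k$ and using \eqref{eq:radial} gives $\lambda_cD_c(u)\le\frac{\nu-1}{\nu+1}E_m(u)$.
\end{proof}

\subsection*{Comparison of consecutive orders}

Let $d=n-2$, and define coefficients $c'=(c'_0,\dots,c'_{m-2})$ for a problem of order $m-1$ by
\begin{equation}\label{eq:cprime}
 c'_{k-1}=\frac{k(d-2k)}{m(d-2m)}\,c_k,\qquad1\le k\le m-1 .
\end{equation}

\begin{lemma}[Lowering the order]\label{lem:lower}
If $m\ge2$, $n\ge8m$ and $c'\ne0$, then $\lambda_{c'}>\lambda_c$.
\end{lemma}

\begin{proof}
Let $W(t)$ be the profile of the radial minimizer for $\lambda_{c'}$. For $0\le i\le m-1$ put
\[
 I_i=\int_0^1|W^{(i)}|^2t^{n/2+i-1}dt,\qquad M_i=\int_0^1|W^{(i)}|^2t^{n/2+i}dt .
\]
Sums in this proof run over $1\le k\le m-1$. The trial profile $U(t)=\int_t^1W$ shows that
\begin{equation}\label{eq:trial}
 \lambda_c\sum c_k4^kM_{k-1}\le4^mM_{m-1}.
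\end{equation}

The ratios $r_i=I_{i-1}/I_i$ are nonincreasing in $i$, by \eqref{eq:radial} and Cauchy--Schwarz in Fourier space. Since $(tW)^{(i)}=tW^{(i)}+iW^{(i-1)}$, an integration by parts gives
\[
 \int_0^1W^{(i)}(tW)^{(i)}t^{n/2+i-1}dt=M_i-\rho_iI_i,
 \qquad\rho_i=\frac i2\Big(\frac n2+i-1\Big)r_i,\quad\rho_0=0 .
\]
Testing the eigenvalue equation for $W$ against $W$ and against $tW$, we obtain
\begin{align*}
 4^mI_{m-1}&=\lambda_{c'}\sum c'_{k-1}4^kI_{k-1},\\
 4^m(M_{m-1}-\rho_{m-1}I_{m-1})&=\lambda_{c'}\sum c'_{k-1}4^k(M_{k-1}-\rho_{k-1}I_{k-1}).
\end{align*}
Hence
\begin{equation}\label{eq:tested}
 4^mM_{m-1}=\lambda_{c'}\sum c'_{k-1}4^k\big(M_{k-1}+(\rho_{m-1}-\rho_{k-1})I_{k-1}\big).
\end{equation}
Monotonicity of the $r_i$ implies $\rho_{m-1}-\rho_{k-1}\le\frac\ell2(\frac n2+m+k-3)\,r_k$. Also
\[
 \Big(\frac n2+k-1\Big)I_{k-1}=-2\int_0^1W^{(k-1)}W^{(k)}t^{n/2+k-1}dt\le2(M_{k-1}I_k)^{1/2},
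\]
which means $r_kI_{k-1}\le16M_{k-1}/(d+2k)^2$. Thus the last factor in \eqref{eq:tested} is at most $(1+\varepsilon_k)M_{k-1}$, where
\[
 \varepsilon_k=\frac{4\ell(d+2m+2k-4)}{(d+2k)^2}.
\]
Now $(d+2k)^2-16k(d-2k)=(d-6k)^2\ge0$. Using $n\ge8m$, we conclude
\[
 k(d-2k)\varepsilon_k\le\frac\ell4(d+2m+2k-4)<\frac{\ell n}2\le\ell(d-2m-2k)=m(d-2m)-k(d-2k).
\]
That is, $(1+\varepsilon_k)c'_{k-1}<c_k$ whenever $c_k>0$. So $4^mM_{m-1}<\lambda_{c'}\sum c_k4^kM_{k-1}$, and \eqref{eq:trial} completes the proof.
\end{proof}

\section{Minimizers are radial}\label{sec:symmetry}

Let $L_{ij}=x_i\partial_j-x_j\partial_i$ be the generators of rotations, and put
\[
 X_i=\sum_jx_jL_{ij}=x_i\,x\cdot\nabla-|x|^2\partial_i,\qquad i=1,\dots,n .
\]
Each $X_i$ is tangent to the spheres about the origin, and so has a global flow $\phi^i_\varepsilon$. In polar coordinates, $X_i$ is $-|x|$ times the $i$-th component of the gradient on the unit sphere. We have
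\begin{equation}\label{eq:fields}
 \dv X_i=(n-1)x_i,\qquad\sum_ix_iX_i=0,\qquad\sum_iX_i^2=|x|^2\sum_{i<j}L_{ij}^2 .
\end{equation}

\begin{lemma}[Averaged second variation]\label{lem:identity}
If $k\ge0$ and $u\in H^k(\R^n)$ has compact support, then
\[
 \frac12\sum_i\frac{d^2}{d\varepsilon^2}\Big|_{\varepsilon=0}E_k(u\circ\phi^i_\varepsilon)
 =-k(n-2-2k)\sum_{i<j}E_{k-1}(L_{ij}u),
\]
where the right side is zero when $k=0$.
\end{lemma}

\begin{proof}
After a change of variable, $E_k(u\circ\phi^i_\varepsilon)$ is the integral of a quadratic expression in the derivatives of $u$ up to order $k$, with coefficients smooth in $(\varepsilon,x)$. So it is smooth in $\varepsilon$, and both sides of the identity are continuous on $H^k$ functions supported in a fixed ball. We may therefore assume $u\in C_c^\infty$.

Write $E_k(\cdot,\cdot)$ for the bilinear form. The $L_{ij}$ are antisymmetric and commute with $\Delta$ and $|x|^2$. By \eqref{eq:fields}, the left side equals
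\[
 S=\sum_i\big(E_k(X_iu)+E_k(u,X_i^2u)\big)
 =\sum_iE_k\Big(\sum_jx_jL_{ij}u\Big)-\sum_{i<j}E_k(L_{ij}u,|x|^2L_{ij}u).
\]
Pass to Fourier space, where the $L_{ij}$ keep their form. Let $G_{ij}=L_{ij}\widehat u$ and $a(s)=s^k$, with $a$ and its derivatives evaluated at $s=|\xi|^2$. Write $|G|^2=\sum_{i<j}|G_{ij}|^2$ and $|\nabla G|^2=\sum_{i<j}|\nabla G_{ij}|^2$. Integrating the last term by parts gives
\begin{equation}\label{eq:S}
 S=\int a\sum_{i,j,l}\partial_jG_{ij}\,\partial_l\overline{G_{il}}-\int a|\nabla G|^2+\int(2sa''+na')|G|^2,
\end{equation}
because $\frac12\Delta\big(a(|\xi|^2)\big)=2sa''+na'$.

The cyclic identity $\partial_lG_{ij}+\partial_iG_{jl}+\partial_jG_{li}=0$ implies
$|\nabla G|^2=\sum_{i,j,l}\partial_lG_{ij}\,\partial_j\overline{G_{il}}$. One more integration by parts then shows that the first two terms of \eqref{eq:S} combine to
\[
 2\int a'\sum_{i,j,l}G_{ij}\,(\xi_l\partial_j-\xi_j\partial_l)\overline{G_{il}}
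 =2\int a'\sum_{i,j,l}G_{ij}\,\overline{L_{lj}L_{il}\widehat u}.
\]
Since $G_{ij}$ is antisymmetric, we may replace $L_{lj}L_{il}$ by its antisymmetrization in $(i,j)$, which is $\frac12[L_{lj},L_{il}]$. For $i\ne j$, this commutator equals $-L_{ij}$ if $l\notin\{i,j\}$ and vanishes otherwise. The last display is thus $-2(n-2)\int a'|G|^2$. Hence
\[
 S=\int\big(2sa''-(n-4)a'\big)|G|^2=-k(n-2-2k)\int s^{k-1}|G|^2 .\qedhere
\]
\end{proof}

\begin{lemma}[Symmetry]\label{lem:symmetry}
Let $m\ge2$ and $n\ge8m$, and assume the induction hypothesis. Then every minimizer for \eqref{eq:relaxed} is radial about some point.
\end{lemma}

\begin{proof}
Let $u$ be a minimizer. The set $A=A(u)$ is bounded by Lemma~\ref{lem:attain}, and we translate its barycenter to the origin. Let $u^i_\varepsilon=u\circ\phi^i_\varepsilon$ and $s_i(\varepsilon)=|A(u^i_\varepsilon)|/\omega$. Then $s_i$ is smooth with $s_i(0)=1$, and \eqref{eq:fields} gives
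\[
 \omega s_i'(0)=-(n-1)\int_Ax_i\,dx=0,\qquad
 \omega\sum_is_i''(0)=\int_A\sum_i\dv(X_i\dv X_i)\,dx=0 .
\]
By \eqref{eq:scale},
\[
 E_m(u^i_\varepsilon)-\Lambda D_c(u^i_\varepsilon)\ge\Lambda\sum_kc_k\big(s_i(\varepsilon)^{-b_k}-1\big)E_k(u^i_\varepsilon),
\]
with equality at $\varepsilon=0$. The second derivatives at $0$ therefore satisfy the same inequality. On the right we get $-\Lambda s_i''(0)\sum_kc_kb_kE_k(u)$, whose sum over $i$ is zero. Summing the left sides by Lemma~\ref{lem:identity} and dividing by $2m(n-2-2m)>0$, we find
\begin{equation}\label{eq:stable}
 \sum_{i<j}E_{m-1}(L_{ij}u)\le\Lambda\sum_{i<j}D_{c'}(L_{ij}u),
\end{equation}
with $c'$ as in \eqref{eq:cprime}.

Each $L_{ij}u$ belongs to $H^{m-1}(\R^n)$ and vanishes almost everywhere outside $A$. If $c'\ne0$, the induction hypothesis gives $E_{m-1}(L_{ij}u)\ge\lambda_{c'}D_{c'}(L_{ij}u)$, while $\lambda_{c'}>\lambda_c\ge\Lambda$ by Lemma~\ref{lem:lower}. So \eqref{eq:stable} forces $L_{ij}u=0$ for all $i,j$. If $c'=0$, the same conclusion is immediate from \eqref{eq:stable}. Thus $u$ is radial.
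\end{proof}

\section{Excluding shells --- proof of Proposition~\ref{prop:relaxed}}\label{sec:shells}

Let $u=U(t)$ be a minimizer, centered as in Lemma~\ref{lem:symmetry}. The set of $t>0$ where $(U,U',\dots,U^{(m-1)})\ne0$ is open, and agrees with $\{U\ne0\}$ up to a null set. Restricting $U$ to any one component gives an admissible function for \eqref{eq:relaxed}. Both $E_m$ and $D_c$ are additive over components, and so each restriction is a minimizer and has support of volume $\omega$. Hence there is only one component, and $u$ is supported on a ball or a shell of volume $\omega$.

In the case of a ball we get $\Lambda=\lambda_c$, and $u$ is a multiple of $u_0$ by Lemma~\ref{lem:gap}. It remains to exclude a shell.

Dilate the shell to have outer radius $1$. The profile is then supported in $[t_0,1]$, for some $0<t_0<1$. Let
\[
 \theta=t_0^{n/2},\qquad L=\log(1/\theta),
\]
so that the hole takes up the fraction $\theta$ of the volume of $B$. The function $\beta=(-1)^mU^{(m)}\in H$ satisfies
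\begin{equation}\label{eq:hole}
 \beta=0\text{ on }(0,t_0),\qquad K_k\beta=0\text{ on }(0,t_0]\quad(0\le k<m).
\end{equation}
The dilation factor was $(1-\theta)^{1/n}$, and $\Lambda\le\lambda_c$. Therefore
\begin{equation}\label{eq:absurd}
 \norm\beta^2\le\sum_k(1-\theta)^{-b_k}\langle T_k\beta,\beta\rangle .
\end{equation}
We will contradict \eqref{eq:absurd}. Two facts are used repeatedly: $2m/n\le1/4$, and $(1-\theta)^b\ge1+b\log(1-\theta)$.

\subsubsection*{Large holes: $L\le\max\{12,\,4\log3m\}$}

Apply \eqref{eq:schur} with $\vartheta$ the indicator function of $(t_0,1)$. In view of \eqref{eq:hole},
\[
 \langle T_k\beta,\beta\rangle\le(1-p_k)\int_0^1\beta^2w_k\,\tau^{\nu-1}d\tau,
\]
where $p_k$ is any lower bound for $P_{k,\tau}(\sigma\le t_0)$ that is independent of $\tau$. Since $K_k\beta_0$ is nonincreasing, we may take $p_k$ to be the corresponding probability for the Beta distribution with parameters $p=n/2+k$ and $\ell$:
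\begin{equation}\label{eq:beta}
 p_k=\theta\,t_0^k\sum_{i=0}^{\ell-1}\frac{p(p+1)\cdots(p+i-1)}{i!}\,(1-t_0)^i .
\end{equation}
Because $\sum_kw_k=1$, we contradict \eqref{eq:absurd} by proving that
\begin{equation}\label{eq:goal}
 1-p_k<(1-\theta)^{b_k}\qquad\text{for every }k .
\end{equation}
Write $b=b_k$ and $a=2k/n$, so that $a+b\le1/4$. The first term of \eqref{eq:beta} gives $p_k\ge\theta^{1+a}$.

If $\theta\ge1/2$, then
\[
 1-p_k\le(1+a)(1-\theta)\le\tfrac54\,2^{-3/4}(1-\theta)^b<(1-\theta)^b .
\]

If $e^{-12}\le\theta\le1/2$, then using $e^y\ge ey$ we have
\[
 p_k\ge\theta e^{-3}e^{12b}\ge12e^{-2}b\theta>(2\log2)\,b\theta\ge-b\log(1-\theta),
\]
which implies \eqref{eq:goal}.

Finally suppose $12<L\le4\log3m$. Then $t_0^k\ge e^{-L/4}\ge1/(3m)$. Also $2L/n\le(\log3m)/m\le1$, and so
\[
 y:=\frac n2(1-t_0)=\frac n2\big(1-e^{-2L/n}\big)\ge(1-e^{-1})L\ge\frac L2+1 .
\]
Let $j=\min\{\ell-1,\lfloor y\rfloor\}$. The sum in \eqref{eq:beta} is at least $\sum_{i\le j}y^i/i!\ge\sum_{i\le j}\binom ji=2^j$. When $j=\ell-1$ we have $2^j\ge\ell$, and when $j=\lfloor y\rfloor$ we have $2^j\ge e^{L/4}$. In either case
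\[
 p_k\ge\frac{\ell\theta}{3m}\ge\frac43\,b\theta>-b\log(1-\theta).
\]
This finishes the proof of \eqref{eq:goal}.

\subsubsection*{Small holes: $L>\max\{12,\,4\log3m\}$}

Here we use the clamped conditions at $t_0$ to keep $\beta$ away from $\beta_0$. Let
\[
 N=\min\{\lceil m/2\rceil,\lfloor L/4\rfloor\},\qquad
 f(\tau)=(\tau-t_0)_+^{N-1}\tau^{1-\nu},\qquad g=\beta_0\mathbf1_{(0,t_0)},
\]
where $f=0$ for $\tau\le t_0$. By \eqref{eq:hole}, the three functions $\beta,f,g$ are mutually orthogonal in $H$.

\emph{Step 1: the angle between $f$ and an indicator function.} Extending the integral to infinity gives
\[
 \norm f^2\le\int_{t_0}^\infty(\tau-t_0)^{2N-2}\tau^{1-\nu}d\tau
 =\frac{(2N-2)!\;t_0^{2N-\nu}}{(\nu-2)(\nu-3)\cdots(\nu-2N)} .
\]
We have $N^2(2N-2)!\le N^{2N}$ by the arithmetic--geometric mean inequality. We also have
\[
 \nu(\nu-2)(\nu-3)\cdots(\nu-2N)\ge(n/2)^{2N}.
\]
Indeed, $2N\le m+1$, so that each factor but the last is at least $n/2$, and $\nu(\nu-2N)\ge(n/2+2)(n/2-1)\ge(n/2)^2$.

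For $t_0<s\le1$ one computes $\langle\mathbf1_{(0,s)},f\rangle=(s-t_0)^N/N$ and $\norm{\mathbf1_{(0,s)}}^2=s^\nu/\nu$. Hence
\begin{equation}\label{eq:angle}
 \frac{\langle\mathbf1_{(0,s)},f\rangle^2}{\norm{\mathbf1_{(0,s)}}^2\norm f^2}\ge\Phi(t_0/s),
 \qquad\Phi(y):=y^{\nu-2N}\Big(\frac{n(1-y)}{2N}\Big)^{2N}.
\end{equation}

Define $y_*\in(t_0,1)$ by $y_*^\nu=3m\theta$. We claim that
\begin{equation}\label{eq:Phi}
 \Phi\ge3m\theta\quad\text{on }[t_0,y_*].
\end{equation}
Since $\log\Phi$ is concave, only the endpoints need checking. At $y_*$ we have
\[
 \frac n{2N}\Big(\frac1{y_*}-1\Big)\ge\frac n{2\nu}\cdot\frac{L-\log3m}N\ge\frac45\cdot\frac{3L}{4N}>1,
\]
and so $\Phi(y_*)\ge y_*^\nu=3m\theta$.

At $t_0$, suppose first that $N=\lfloor L/4\rfloor$. Then $N\ge3$, which implies $16^N\ge e^{2N+2}\ge e^{L/2}$. Since $1/t_0-1\ge2L/n$,
\[
 \Phi(t_0)\ge\theta\,t_0^m\,(L/N)^{2N}\ge\theta e^{-L/4}16^N\ge\theta e^{L/4}>3m\theta .
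\]
Otherwise $N=\lceil m/2\rceil\le L/4$. Then $t_0^{\nu-2N}\ge\theta$. Also $1-t_0\ge1-e^{-8N/n}\ge(1-e^{-1})8N/n$, because $8N/n\le1$. Thus $\Phi(t_0)\ge(5/2)^m\theta\ge3m\theta$, proving \eqref{eq:Phi}.

\emph{Step 2: the angle between $\beta$ and $\beta_0$.} Put $s_*=t_0/y_*\in(t_0,1)$, and split
\[
 \beta_0=\beta_1+\beta_2,\qquad\beta_1=(\beta_0-\beta_0(s_*))_+,\qquad\beta_2=\min\{\beta_0,\beta_0(s_*)\}.
\]
The function $\beta_1$ is nonincreasing and supported in $(0,s_*]$. Therefore
\[
 \norm g^2\ge\norm{\beta_1\mathbf1_{(0,t_0)}}^2\ge(t_0/s_*)^\nu\norm{\beta_1}^2=3m\theta\norm{\beta_1}^2 .
\]
The function $\beta_2$ is a positive superposition of the indicators $\mathbf1_{(0,s)}$ with $s_*\le s\le1$. By \eqref{eq:angle}, \eqref{eq:Phi} and Minkowski's inequality,
\[
 \langle\beta_0,f\rangle\ge\langle\beta_2,f\rangle\ge(3m\theta)^{1/2}\norm{\beta_2}\norm f .
\]
Now apply Bessel's inequality to the unit vector $\beta_0$ and the orthogonal family $\beta,f,g$, noting $\langle\beta_0,g\rangle=\norm g^2$. We obtain
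\[
 1-\frac{\langle\beta_0,\beta\rangle^2}{\norm\beta^2}\ge3m\theta\big(\norm{\beta_1}^2+\norm{\beta_2}^2\big)\ge\frac{3m\theta}2 .
\]

\emph{Step 3: conclusion.} Lemma~\ref{lem:gap} and the bound $\nu+1\le3n/4$ now give
\[
 \frac{\langle T\beta,\beta\rangle}{\norm\beta^2}\le1-\frac{3m\theta}{\nu+1}\le1-\frac{4m\theta}n<(1-\theta)^{2m/n}.
\]
Since $b_k\le2m/n$ for every $k$, this contradicts \eqref{eq:absurd}. Shells are excluded, and the induction is complete. \qed

\section{Attainment and compact support --- proof of Lemma~\ref{lem:attain}}\label{sec:attain}

Applying the Faber--Krahn inequality to derivatives gives
\begin{equation}\label{eq:poincare}
 E_i(v)\le C|A(v)|^{2/n}E_{i+1}(v),\qquad0\le i<m,
\end{equation}
and so $\Lambda>0$. Write $Q=E_m-\Lambda D_c$. If $|A(v)|\le s\omega$ with $0<s\le1$, then \eqref{eq:scale} implies $E_m(v)\ge\Lambda s^{-2/n}D_c(v)$. Equivalently,
\begin{equation}\label{eq:small}
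 Q(v)\ge\Lambda(s^{-2/n}-1)D_c(v)\qquad\text{and}\qquad Q(v)\ge(1-s^{2/n})E_m(v).
\end{equation}
In particular, every minimizer has $|A(u)|=\omega$.

\subsubsection*{Existence}

Take a minimizing sequence with $D_c(u_j)=1$. It is bounded in $H^m$ by \eqref{eq:poincare}, and its $L^2$ norms are bounded below by interpolation. The sets $A(u_j)$ have bounded measure, and so Sobolev's inequality gives $|\{|u_j|>\varepsilon\}|\ge\varepsilon$ for some fixed $\varepsilon>0$. Lieb's compactness lemma~\cite{Li} states that a bounded sequence in $H^1$ with this property has, after translations, a subsequence with nonzero weak limit. Thus we may assume $u_j\to u\ne0$ weakly in $H^m$, strongly in $H^{m-1}_{\rm loc}$ and almost everywhere. By Fatou's lemma, $|A(u)|\le\omega$.

Put $v_j=u_j-u$. Weak convergence gives $E_m(v_j)\to\Lambda-E_m(u)$ and $D_c(v_j)\to1-D_c(u)$. Let $0\le\eta\le1$ be smooth, vanishing on $B_R$ and equal to $1$ outside $B_{2R}$. Local strong convergence shows
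\[
 E_m(\eta v_j)\le E_m(v_j)+o(1),\qquad D_c(\eta v_j)=D_c(v_j)+o(1).
\]
Moreover,
\[
 \limsup_j|A(\eta v_j)|\le\omega-|A(u)\cap B_R|+|A(u)\setminus B_R|<s\omega
\]
for some $s<1$, if $R$ is fixed large enough. Hence
\[
 \Lambda\ge E_m(u)+\Lambda s^{-2/n}(1-D_c(u))\ge\Lambda D_c(u)+\Lambda s^{-2/n}(1-D_c(u)).
\]
Since $D_c(u)\le1$, it follows that $D_c(u)=1$ and $E_m(u)=\Lambda$.

\subsubsection*{Compact support}

Let $u$ be any minimizer, normalized by $D_c(u)=1$. Put
\[
 V(r)=|A(u)\setminus B_r|,\qquad Y(r)=\norm u^2_{H^{m-1}(\{|x|>r\})}.
\]
For $0<\delta\le1$, choose a cutoff $\eta$ that is $0$ on $B_r$ and $1$ outside $B_{r+\delta}$, with $|\nabla^i\eta|\le C\delta^{-i}$. The form $Q$ is nonnegative on functions vanishing outside $A(u)$, and $Q(u)=0$. So $Q(u,\eta u)=Q(u,\eta^2u)=0$, and
\[
 Q((1-\eta)u)=Q(\eta u)=Q(\eta u)-Q(u,\eta^2u)\le C\delta^{-2m}Y(r).
\]
For the last inequality, note that the difference equals $-\frac12\langle u,[\eta,[\eta,\mathcal P]]u\rangle$, where $\mathcal P$ is the differential operator of $Q$. The double commutator has order at most $2m-2$, and its coefficients are supported in $r\le|x|\le r+\delta$.

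Take $r$ so large that $V(r)\le\omega/2$ and $D_c((1-\eta)u)\ge1/2$ for all such cutoffs. The first estimate in \eqref{eq:small}, applied to $(1-\eta)u$, gives
\[
 V(r+\delta)\le C\delta^{-2m}Y(r).
\]
The second estimate, applied to $\eta u$ and combined with \eqref{eq:poincare}, gives
\[
 Y(r+\delta)\le CV(r)^{2/n}\delta^{-2m}Y(r).
\]
Together these imply
\[
 Y(r+2\delta)\le C\delta^{-2m(1+2/n)}Y(r)^{1+2/n}.
\]
Start from a radius $r$ at which $Y(r)$ is sufficiently small, and iterate with $\delta=2^{-i}$, $i\ge1$. De Giorgi's iteration lemma yields $Y(r+2)=0$, so that $u$ has compact support. \qed

\section{Equality in Theorem~\ref{thm:main}, and proof of Corollary~\ref{cor}}\label{sec:equality}

Suppose $|\Omega|=\omega$ and equality holds in \eqref{eq:main}. Since $\Omega$ has finite volume, $H_0^m(\Omega)$ embeds compactly into $H^{m-1}(\R^n)$, and so $\Lambda_c(\Omega)$ is attained. The eigenfunction is a minimizer for \eqref{eq:relaxed}. By Proposition~\ref{prop:relaxed}, we may translate $\Omega$ so that $u_0\in H_0^m(\Omega)$.

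As $u_0>0$ in $B$ and $|\Omega|=|B|$, the sets $\Omega$ and $B$ agree up to a null set. Openness of $\Omega$ then gives $\Omega\subset B$. If $\varphi\in C_c^\infty(B)$, then $\varphi/u_0\in C_c^\infty(B)$, and hence $\varphi=(\varphi/u_0)u_0\in H_0^m(\Omega)$. Thus $H_0^m(\Omega)=H_0^m(B)$.

Conversely, if $\Omega\subset B'$ and the two spaces coincide, then $\Omega$ and $B'$ have the same volume and the same eigenvalue. This completes the proof of Theorem~\ref{thm:main}. \qed

\medskip
For Corollary~\ref{cor}(a), it remains to evaluate $\Lambda_{m,m-1}(B)$. By Proposition~\ref{prop:relaxed} we may restrict to radial functions. Formula \eqref{eq:radial} turns $E_m/E_{m-1}$ into the Dirichlet quotient of the radial function $U^{(m-1)}(|y|^2)$ on the unit ball of $\R^{n+2m-2}$. Its minimum is $j_{n/2+m-2}^2$.

For part (b), take $c=(\mu(\Omega^*),\tau_1,\dots,\tau_{m-1})$. Then $\Lambda_c(\Omega^*)=1$, and so $E_m\ge D_c$ on $H_0^m(\Omega)$. This says that $\mu(\Omega)\ge\mu(\Omega^*)$. \qed

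\section{Prescribed diameter --- proof of Proposition~\ref{prop:diam}}\label{sec:diam}

Let $u\in C_c^\infty(\Omega)$ and $a(s)=\sum_ka_ks^{2k}$. Fix a unit vector $e$. The function $s\mapsto\widehat u(se)$ is the one-dimensional Fourier transform of a smooth function supported in the projection of $\Omega$ onto the line $\R e$. That projection lies in an interval of length $2R$. After multiplying by a unimodular exponential, we obtain the transform $g$ of a smooth function supported in $[-R,R]$, with $|g(s)|=|\widehat u(se)|$ for real $s$.

Write $g(s)=G_0(s^2)+sG_1(s^2)$ with $G_0$ and $G_1$ entire. The functions
\[
 G_0(\zeta\cdot\zeta)\qquad\text{and}\qquad\zeta_1G_1(\zeta\cdot\zeta)
\]
are entire on $\mathbb C^n$ and rapidly decreasing on $\R^n$. They are bounded by $C(1+|\zeta|)e^{R|\operatorname{Im}\zeta|}$, because $|\operatorname{Im}\sqrt{\zeta\cdot\zeta}\,|\le|\operatorname{Im}\zeta|$. By the Paley--Wiener--Schwartz theorem~\cite[Theorem~7.3.1]{Hor}, they are the Fourier transforms of smooth functions supported in $\overline{B_R}$.

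Applying the hypothesis to the real and imaginary parts of those two functions gives
\[
 \int_0^\infty a(s)|G_0(s^2)|^2s^{n-1}ds\ge0,\qquad
 \int_0^\infty a(s)|sG_1(s^2)|^2s^{n-1}ds\ge0 .
\]
Adding these inequalities, we find
\[
 \int_0^\infty a(s)\big(|\widehat u(se)|^2+|\widehat u(-se)|^2\big)s^{n-1}ds\ge0 .
\]
Integration over $e$ gives $\sum_ka_kE_k(u)\ge0$, and density extends this to $H_0^m(\Omega)$. \qed

\end{document}
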